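\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\OO}{\widetilde{O}}
\newcommand{\td}{\tilde{d}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\dist}{dist}

\title{Exact Shortest Paths in Embedded Planar Graphs\\ in a Constant Number of Massively Parallel Rounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study planar graphs that come with a straight-line drawing in the \emph{massively parallel computation} (MPC) model, with $n^\delta$ memory per machine for an arbitrary constant $\delta>0$. Chang and Zheng [SODA 2024] gave constant-round $(1+\eps)$-approximations for shortest paths, cuts and flows in this setting, and asked whether the error can be removed. We remove it. For polynomially bounded integer weights, we compute in $O(1)$ rounds the \emph{exact} (i) single source shortest paths, (ii) shortest cycle length, (iii) global min-cut value, and (iv) $st$-max-flow value. The total memory is $O(n^{1+\gamma})$ for any constant $\gamma>0$.

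The shortest path algorithm also handles directed acyclic graphs. This gives constant-round algorithms for (v) exact weighted edit distance and (vi) the discrete Fr\'echet distance, using $O(n^{2+\gamma})$ total memory. Simulated sequentially, it computes edit distance in polynomial time and $O(n^\delta)$ space, where the previous bound was $n/2^{\Theta(\sqrt{\log n})}$.

The main technique is a decomposition of the paths that run between zero-cost separator paths. Each of them can either be rerouted through one of a few hub vertices, or is confined to one of a family of vertex-disjoint strips.
\end{abstract}

\section{Introduction}

In the MPC model~\cite{KSV10}, the input is spread over machines that each hold $O(\mathcal S)$ words of $O(\log n)$ bits. In one round, a machine computes locally and then exchanges $O(\mathcal S)$ words with the others. An algorithm is \emph{fully scalable} if it works with $\mathcal S=n^\delta$ for every constant $\delta>0$. Under the 1-vs-2-cycles conjecture, such algorithms need $\Omega(\log n)$ rounds even for connectivity of planar graphs.

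Holm and T\v{e}tek~\cite{HT23} found that this obstacle disappears if the graph is \emph{embedded}, that is, given with a crossing-free straight-line drawing. Their constant-round algorithms need $\mathcal S=n^{2/3+\Omega(1)}$. Chang and Zheng~\cite{CZ24} obtained fully scalable constant-round algorithms for connectivity and minimum spanning trees, and $(1+\eps)$-approximations for shortest paths, cuts and flows. To our knowledge these remain the best results for embedded planar graphs; see also~\cite{CQ26}. Their third open question concerns the approximation error:

\begin{center}
\begin{minipage}{0.85\textwidth}
\textit{Can distances, cuts and flows in embedded planar graphs be computed exactly by a fully scalable algorithm in $O(1)$ rounds?}
\end{minipage}
\end{center}

We show that they can, with almost linear total memory.

\subsection{Our contributions}

Throughout, $\delta,\gamma\in(0,1)$ are arbitrary constants, weights are integers in $[0,n^{O(1)}]$, and coordinates have $O(\log n)$ bits. The MPC algorithms are randomized and succeed with high probability.

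\begin{table}[ht]
\centering\small
\begin{tabular}{lllll}
Problem & Guarantee & Rounds & Total space & Source\\ \hline
SSSP & $1+\eps$, undirected & $O(1)$ & $O(n)$ & \cite{CZ24}\\
 & exact, undirected or acyclic & $O(1)$ & $O(n^{1+\gamma})$ & Theorem~\ref{thm:sssp}\\ \hline
APSP, diameter, radius & $1+\eps$ & $O(1)$ & $O(n^2)$ & \cite{CZ24}\\
 & exact & $O(1)$ & $O(n^{2+\gamma})$ & Corollary~\ref{cor:apsp}\\ \hline
Shortest cycle, & $1+\eps$ & $O(1)$ & $O(n)$ & \cite{CZ24}\\
min-cut, max-flow & exact & $O(1)$ & $O(n^{1+\gamma})$ & Theorem~\ref{thm:cuts}\\ \hline
Edit distance & $1+\eps$, symmetric costs & $O(1)$ & $\OO(n^{2-\delta})$ & \cite{HSS19,CZ24}\\
 & exact, arbitrary costs & $O(1)$ & $O(n^{2+\gamma})$ & Theorem~\ref{thm:edit}\\ \hline
Discrete Fr\'echet distance & exact & $O(\log n)$ & $O(n^{2+\gamma})$ & \cite{BFFF26}\\
 & exact & $O(1)$ & $O(n^{2+\gamma})$ & Theorem~\ref{thm:edit}\\ \hline
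\end{tabular}
\caption{Results with $n^\delta$ memory per machine. The graph problems are on embedded planar graphs.}
\end{table}

\begin{theorem}[Exact SSSP]\label{thm:sssp}
Let $G$ be an embedded planar graph with $n$ vertices that is either undirected or directed and acyclic. The exact distances from a given source, and a shortest path tree, can be computed in $O(1)$ rounds with $O(n^\delta)$ space per machine and $O(n^{1+\gamma})$ total space.
\end{theorem}

Running the algorithm from all sources at once gives the following.

\begin{corollary}[Exact APSP]\label{cor:apsp}
For the same graphs, all pairwise distances, and hence the diameter and the radius, can be computed in $O(1)$ rounds with $O(n^\delta)$ space per machine and $O(n^{2+\gamma})$ total space.
\end{corollary}

\paragraph{Cycles, cuts and flows.} The other graph problems approximated in~\cite{CZ24} become exact as well.

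\begin{theorem}[Exact cycles and cuts]\label{thm:cuts}
In a connected undirected embedded planar graph, the length of a shortest cycle, the value of a global min-cut, and the value of a maximum $st$-flow can be computed within the bounds of Theorem~\ref{thm:sssp}.
\end{theorem}

\paragraph{An application to edit distance.} Since acyclic graphs are allowed, edit costs need not be symmetric.

\begin{theorem}[Exact edit distance]\label{thm:edit}
The weighted edit distance of two strings of length $n$, and the discrete Fr\'echet distance of two sequences of $n$ points in constant dimension, can be computed in $O(1)$ rounds with $O(n^\delta)$ space per machine and $O(n^{2+\gamma})$ total space.
\end{theorem}

\paragraph{An application to small space.} For polynomial-time algorithms, the best space bound we know of for planar shortest paths is $O(n^{1/2+\eps})$~\cite{CT15}. For edit distance and longest common subsequence it is $n/2^{\Theta(\sqrt{\log n})}$~\cite{KHO21}; see also~\cite{CDK26}.

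\begin{theorem}[Polynomial time and small space]\label{thm:space}
Distances in undirected or acyclic planar graphs, edit distance, and the length of a longest common subsequence can be computed deterministically in polynomial time and $O(n^\delta)$ space. No drawing is required.
\end{theorem}

\paragraph{Limitations.} Our total space exceeds that of~\cite{CZ24} by a factor $n^\gamma$, and by $n^{\gamma+\delta}$ for edit distance. General planar digraphs are not covered. The constant number of rounds grows very quickly as $\delta$ or $\gamma$ decreases.

\subsection{Technical overview}

\paragraph{Technical barriers.} Chang and Zheng replace each piece of the graph by a smaller planar emulator~\cite{CKT22} and recurse on the result. An exact planar emulator for $k$ terminals may need $\Omega(k^2)$ vertices, so it saves nothing. Scaling turns approximate distances into exact ones, but it reweights the graph by potentials. The reweighted graph is directed, and the emulators no longer apply.

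\paragraph{Overview of the algorithm.} We never compress the graph. We pass to subgraphs and add shortcut arcs. Let $\rho$ be a small power of $n$. We want shortcuts that give $(1+O(1/\rho))$-approximate paths with $O(1)$ hops. This precision is so high that $O(1)$ scaling steps make the distances exact. By induction, we can already handle graphs that are about $\rho$ times smaller.

We first change potentials until the graph has a zero-cost spanning forest with few trees. Each step takes a separator made of whole trees and grows shortest paths from it, which divides the number of trees by about $\rho$. At the end, a few zero-cost directed paths, the \emph{walls}, cut the graph into small pieces.

The walls may be long, and they are free in one direction only, so we cannot simply place portals on them. This is the main difficulty. We cut the walls into short parts and consider a subpath from one part to another. If a cheap path crosses it in a suitable way, an exchange argument reroutes it through one of a few \emph{hubs}, and one machine can handle all hubs. The remaining cheap subpaths form \emph{strips}, and the key fact is that different strips are vertex-disjoint. The strips are thus the edges of a small planar graph whose vertices are the wall parts. A separator of that graph gives new walls that are $\rho$ times shorter in total. After $O(1)$ repetitions, every wall vertex can be a hub.

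\subsection{Additional related work}

Several ingredients are known. The exchange argument is the Monge property of planar distances~\cite{FR06}. Separators made of tree paths go back to Lipton and Tarjan~\cite{LT79}, and Thorup~\cite{Tho04} used directed separator paths with a few connections per distance scale. We cut graphs into layers as Baker did~\cite{Bak94}. Our use of the number of trees as a measure of progress was suggested by Stolee and Vinodchandran~\cite{SV12}, who compress reachability in embedded acyclic graphs with few sources. Section~\ref{sec:exact} is a constant-round version of the reductions of Klein and Subramanian~\cite{KS97} and Rozho\v{n} et al.~\cite{RHMGZ23}. Section~\ref{sec:cuts} parallelizes the methods of~\cite{IS79,Rei83,CFN04}. The strip decomposition and the recursion on wall length are, to our knowledge, new.

Koo~\cite{Koo24} multiplies two unit-Monge matrices in $O(1)$ MPC rounds, which gives longest increasing subsequences in $O(\log n)$ rounds. Chakraborty and Tewari~\cite{CT17} decide reachability in layered planar digraphs in polynomial time and $O(n^\delta)$ space. Theorem~\ref{thm:space} extends this to distances and to all acyclic planar digraphs.

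\subsection{Roadmap}

Section~\ref{sec:prelim} fixes notation and Section~\ref{sec:sep} constructs two kinds of separators. Section~\ref{sec:walls} develops walls and strips. Section~\ref{sec:alg} proves Theorems~\ref{thm:sssp} and~\ref{thm:cuts}, and Section~\ref{sec:edit} proves Theorems~\ref{thm:edit} and~\ref{thm:space}. Section~\ref{sec:open} lists open questions.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Massively parallel computing.} Sorting, prefix sums and broadcasts take $O(1)$ rounds~\cite{GSZ11}. From now on
\[
\rho=\lceil n^{\min(\delta,\gamma)/50}\rceil,\qquad \eps=1/\rho ,
\]
so a table of $O(\rho^{24})$ words fits on one machine. We assume that $n$ is large. Hidden constants may depend on $\delta$, $\gamma$ and the number of words per input value, and $\OO$ hides powers of $\log n$.

\paragraph{Cycle-symmetric graphs.} We view a digraph as a simple undirected graph in which each edge carries one or both of its arcs. Arcs have nonnegative integer costs $c$. Connectivity and planarity refer to the undirected graph, and deleting an edge deletes both arcs.

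A digraph is \emph{cycle-symmetric} if the reverse of every directed closed walk is a directed walk of the same cost. Undirected graphs are cycle-symmetric, and so, vacuously, are acyclic ones. The property survives the deletion of vertices and edges, and cost changes of the form $c(u,v)\mapsto \alpha c(u,v)+\alpha'+\varphi(u)-\varphi(v)$.

An \emph{expansion} of $G$ replaces each vertex by a set of copies connected by zero-cost two-way edges, and each edge by one or more copies between the corresponding sets. Walks lift and project at equal cost, so expansions preserve distances and cycle-symmetry.

\begin{observation}\label{obs:along}
Let $W$ be a zero-cost directed path in a cycle-symmetric graph, and let $u,v\in W$ with $v$ reachable from $u$. Then one can walk from $u$ to $v$ along $W$, and this is a shortest path.
\end{observation}
\begin{proof}
This is clear if $u$ precedes $v$. Otherwise, a shortest $u$--$v$ path and the part of $W$ from $v$ to $u$ form a closed walk of cost $\dist(u,v)$. Its reverse has the same cost and contains the walk from $u$ to $v$ along $W$.
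\end{proof}

\paragraph{Drawings.} A graph is \emph{drawn} if its edges are non-crossing polylines with $O(1)$ bends and rational coordinates of $O(\log n)$ bits. Disjoint segments of such a drawing are at distance $n^{-O(1)}$ or more. So we can reserve a small square around each vertex and bend, and a thin corridor along each segment. This allows two local changes in $O(1)$ rounds.

First, we can cut the edges at a vertex where they leave its square, and join the cut points by a path along the square. This gives an expansion of maximum degree three, and we do it once, to the input. Second, in a graph of bounded degree, we can replace each edge by $O(1)$ parallel copies and each vertex by a plane gadget of constant size.

An \emph{instance} is a connected, drawn, cycle-symmetric graph of bounded degree. A subgraph of an instance is processed one component at a time, in parallel.

\paragraph{Euler tours.} A \emph{dart} $(v,e)$ is an edge $e$ together with an end $v$. Let $T$ be a spanning tree of a plane graph. The \emph{tour} of $T$ is the following cyclic order of all darts of the graph. If $e\notin T$, then $(v,e)$ is followed by the next dart around $v$. If $e=vw\in T$, it is followed by the dart after $(w,e)$ around $w$.

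The tour is traced by a simple closed curve around $T$. The non-tree edges run outside this curve, so their pairs of darts do not interleave. The darts at the vertices of a subtree hanging from one tree edge are consecutive.

We use two results of Chang and Zheng.

\begin{theorem}[{\cite[Theorems 1.2 and 1.5]{CZ24}}]\label{thm:cz}
In an undirected embedded planar graph with positive weights, a minimum spanning forest and $2$-approximate distances from a given source can be computed in $O(1)$ rounds with $O(n^\delta)$ space per machine and linear total space.
\end{theorem}

\begin{lemma}[Tours and components]\label{lem:tour}
Let $G'$ be a subgraph of an instance $G$ with $\nu$ vertices. In $O(1)$ rounds and $O(\rho\nu)$ total space, we can compute a spanning tree $T$ of $G$ that contains a spanning forest of $G'$, the position of every dart in its tour, and labels for the components of $G'$.
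\end{lemma}
\begin{proof}
We subdivide at bends whenever we use Theorem~\ref{thm:cz}. Let $T$ be a minimum spanning tree in which edges of $G'$ are cheaper than the others. Draw its tour, cut open at one dart, as a path with $t$ edges.

To rank this path, sample $\rho$ of its edges. For each sample in parallel, give that edge weight $10t$ and all others weight $1$. Approximate distances from the first vertex reveal which vertices lie beyond the sample. So every vertex learns which of the resulting subpaths contains it. With high probability each subpath has $O(t\log n/\rho)$ edges. We recurse until the subpaths fit on a machine, which takes $O(1)$ levels, and add offsets by prefix sums.

The edges of $T$ outside $G'$ form a system of parentheses along the tour. Label each vertex by the innermost pair that encloses it. This takes one prefix sum and one sort by depth and position.
\end{proof}

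\paragraph{Shortcuts and hubs.} A \emph{shortcut} of $G$ is an arc $(u,v)$ of weight at least $\dist_G(u,v)$. Our sets of shortcuts always include the arcs of $G$. A set of shortcuts \emph{covers} a $u$--$v$ walk $Q$ if it contains a $u$--$v$ path with $O(1)$ arcs and weight at most $(1+O(\eps))c(Q)$. A \emph{hopset} is a set of shortcuts that covers all walks. The constants are uniform over the walks considered. They grow with each level of our recursions, whose depth is constant.

For \emph{labels} $\ell(u)\in\{0,\dots,n^{O(1)}\}\cup\{\infty\}$, put
\[D_\ell(v)=\min_u\bigl(\ell(u)+\dist_G(u,v)\bigr).\]
Given a hopset, $O(1)$ Bellman--Ford steps compute values between $D_\ell$ and $(1+O(\eps))D_\ell$. The same holds with all arcs reversed.

\begin{lemma}[Hub lemma]\label{lem:hub}
Let $E$ be a set of shortcuts and $Z$ a set of at most $\rho^{12}$ vertices. In $O(1)$ rounds we can add $|Z|^2$ shortcuts that, with $E$, cover every walk that can be cut at vertices of $Z$ into any number of pieces covered by $E$.
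\end{lemma}
\begin{proof}
Run $O(1)$ Bellman--Ford steps on $E$ from every vertex of $Z$. Send the resulting $Z\times Z$ table to one machine, close it under concatenation, and add its entries as shortcuts. The part of the walk between its first and last cut now needs one hop.
\end{proof}

\section{Separators from Euler tours}\label{sec:sep}

Until the end of Section~\ref{sec:hopset}, we fix a bound $\nu>\rho^{12}$ on the number of vertices of the current instance. A graph is \emph{small} if it has at most $12\nu/\rho$ vertices.

\subsection{Separators made of few trees}

\begin{lemma}\label{lem:trees}
Let $G$ be an instance with a spanning forest $\cT$ of $m$ trees. In $O(1)$ rounds we can find a union $X$ of $O(m/\rho+\rho^2)$ of these trees such that all components of $G-X$ are small.
\end{lemma}
\begin{proof}
Extend $\cT$ to a spanning tree $T$. Cut the tour into $O(\rho^3)$ intervals, each with at most $\nu/\rho^3$ darts and at most $\lceil m/\rho^3\rceil$ darts of edges in $T\setminus\cT$. An interval meets $O(m/\rho^3+1)$ trees.

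Call two intervals adjacent if they are consecutive, if they contain the two darts of a non-tree edge, or if they contain two darts that are consecutive around a vertex. This graph is planar: draw the second kind of adjacency outside the tour curve and the third kind inside, and contract the intervals.

A planar graph with $p$ vertices has $O(p/\sqrt r)$ vertices whose removal leaves components of size at most $r$~\cite{LT79,Fre87}. So one machine finds $O(\rho^2)$ intervals whose removal leaves components of at most $\rho^2$ intervals. Let $X$ be the union of the trees that the removed intervals meet. The darts at two adjacent vertices outside $X$ all lie in one remaining component. Hence each component of $G-X$ has at most $\nu/\rho$ darts.
\end{proof}

\subsection{Separators made of few tree paths}

\begin{lemma}[Marking lemma]\label{lem:mark}
Consider the tour of a spanning tree $T$ of a plane multigraph, with nonnegative weights of total $w$ on the darts. We can mark $O(\rho)$ darts, including the first, and partition the rest into groups of weight at most $2w/\rho$ with the following property. Two unmarked darts are in the same group if they are consecutive in the tour or form a non-tree edge. Given the tour, this takes $O(1)$ rounds.
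\end{lemma}
\begin{proof}
Cut the tour into $O(\rho)$ intervals, each of which is a single dart or has weight at most $w/\rho$. Mark the first dart of each. For each pair of distinct intervals joined by a non-tree edge, mark the darts of the two outermost such edges. These pairs form an outerplanar graph, so there are $O(\rho)$ of them.

For one such pair, consider the darts that lie strictly between the two outermost edges, in either interval. Since non-tree edges do not interleave, a non-tree edge with one dart in this set has both darts in it. In particular, the set contains no marked dart. We make it a group. No other unmarked dart belongs to a non-tree edge between distinct intervals, so the remaining unmarked darts of each interval can form one more group.
\end{proof}

The \emph{marked subtree} $Y$ is the smallest subtree of $T$ that contains the vertices of all marked darts. It is a union of $O(\rho)$ paths that start at the first vertex of the tour, and it can be found by prefix sums. The darts of a component of $T-V(Y)$ are consecutive and unmarked. Therefore, \emph{after deleting $V(Y)$ from the graph, the darts of each component lie in one group}.

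\section{Walls and strips}\label{sec:walls}

In this section $\hG$ is an instance with at most $2\nu$ vertices, $h=O(\rho^2)$ is a given positive integer, and $K=\rho^5$. We assume that hopsets of small instances can be computed in $O(1)$ rounds.

\subsection{Wall systems}

\begin{definition}[Wall system]
A \emph{wall system} consists of a subgraph $H$ of $\hG$ and disjoint sequences of edges of $H$, called \emph{walls}. The edges in the walls are called \emph{gates}. We require:
\begin{itemize}
\item[(W1)] The gates are vertex-disjoint zero-cost two-way edges, each with a \emph{left} and a \emph{right} end. The distance in $\hG$ from a gate to any later gate of its wall is zero.
\item[(W2)] All components of the graph $F$, obtained from $H$ by deleting the gates, are small.
\item[(W3)] There are a plane drawing of $H$ and a topological tree, the \emph{frame}, that meets the drawing only by crossing each gate once. The walls correspond to disjoint branch-free arcs of the frame. Each arc crosses the gates of its wall in order, with the left ends on its left.
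\end{itemize}
\end{definition}

The left ends of a wall form its \emph{left side}, and the right ends form its \emph{right side}. Cutting the sphere along the frame gives a disk that contains $F$, with the sides attached to its boundary by half-gates. We orient the boundary so that right sides are traversed forward and left sides backward. For sides $A\neq B$, let $(A,B)$ be the set of sides strictly after $A$ and before $B$. Two paths in $F$ whose ends interleave on the boundary share a vertex.

The algorithm stores only the cyclic order of the sides. The drawing in (W3) serves the analysis, and need not be the drawing of $\hG$. Splitting a wall into consecutive parts gives a wall system again.

A \emph{slide} is a zero-cost move from a gate to the same or a later gate of its wall. We cover all slides with $O(\nu\log\nu)$ shortcuts of weight zero. For this, join each gate in the first half of a wall to the middle gate, join the middle gate to each gate in the second half, and recurse on the halves.

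A path in $H$ is \emph{one-way} if it uses at most $h$ gates, each from left to right. The goal of this section is the following lemma.

\begin{lemma}[One-way lemma]\label{lem:oneway}
Given a wall system with at most $K$ walls, we can compute in $O(1)$ rounds shortcuts of $\hG$ that cover all its one-way paths.
\end{lemma}

\subsection{Rounding to hubs}

Consider a system with at most $2K$ walls, and write $d$ for distance in $F$. By (W2), we can compute a hopset of $F$. Let $\td$ be the hop-bounded distance that it defines, so $d\le\td\le\lambda d$ with $\lambda=1+O(\eps)\le2$. Distances to or from a set are minima over the set. Put $\eta=(1+\eps)\lambda-1=O(\eps)$.

The \emph{levels} are $0$ and the powers $(1+\eps)^j$, $j\ge0$, up to the first that exceeds all finite values of $\td$. For every ordered pair of distinct sides $A,B$ and every level $\mu$, we choose two \emph{hubs}, if they exist:
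\begin{itemize}
\item the last vertex $a\in A$ with $\td(a,B)\le\mu$, and
\item the first vertex $u\in B$ with $\td(A,u)\le\mu$.
\end{itemize}
Here first and last refer to the order of the wall. There are $O(K^2\rho\log n)=o(\rho^{12})$ hubs, and two hopset queries per side find them.

Let $a\in A$ have finite $d(a,B)$, and take the least level that is at least $\td(a,B)$. Its hub $a'\in A$ is not earlier than $a$, and
\begin{equation}\label{eq:hub}
d(a',B)\le(1+\eps)\td(a,B)\le(1+\eta)\,d(a,B).
\end{equation}
Symmetrically, if $u\in B$ has finite $d(A,u)$, there is a hub $u'\in B$, not later than $u$, with $d(A,u')\le(1+\eta)d(A,u)$.

A \emph{rounding} of a path in $F$ is a walk with the same ends that visits a hub and consists of one path in $F$ and at most two slides.

\begin{lemma}[Rounding lemma]\label{lem:round}
Let $R$ be a path in $F$ from $a\in A$ to $u\in B$, where $A\neq B$ are sides. Then $R$ has a rounding of cost at most
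\begin{itemize}
\item[(a)] $(1+\eta)c(R)$, if $A$ and $B$ are both right sides or both left sides;
\item[(b)] $c(R)+\eta\,d(a,B')$, if $A$ is a right side, $B'\in(B,A)$, and $d(a,B')<\infty$;
\item[(c)] $c(R)+\eta\,d(A',u)$, if $B$ is a left side, $A'\in(A,B)$, and $d(A',u)<\infty$.
\end{itemize}
\end{lemma}
\begin{proof}
For (b), take the hub $a'$ given by \eqref{eq:hub} for $B'$, and a shortest path $R'$ from $a'$ to $B'$, ending at $u'$. Either $a'=a$, or the cyclic order is $a,a',u,u'$. In both cases $R$ and $R'$ meet. Exchanging their tails gives
\[
d(a',u)+d(a,B')\le c(R)+c(R')\le c(R)+(1+\eta)d(a,B').
\]
Slide from $a$ to $a'$ and then take a shortest path to $u$.

For (c), take the hub $u'\in B$ for $A'$, and a shortest path from $A'$ to $u'$, starting at $a'$. Left sides are traversed backward, so either $u'=u$ or the cyclic order is $a,a',u,u'$. The exchange gives $d(a,u')\le c(R)+\eta\,d(A',u)$, and we slide from $u'$ to $u$.

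For (a), choose $a',R',u'$ as in (b), but with $B'=B$, and note that $d(a,B)\le c(R)$. If $u'$ is not later than $u$, slide to $a'$, follow $R'$, and slide to $u$. Otherwise $R$ and $R'$ meet, because $A$ and $B$ are traversed in the same direction. The exchange in (b) then applies.
\end{proof}

\subsection{Strips}

The \emph{scales} are $0,1,2,4,\dots$, up to twice the sum of all costs. There are $O(\log n)$ of them. Fix a scale $\kappa$. For a right side $A$ and a left side $B$, define
\begin{align*}
A_B&=\{a\in A:\td(a,B')>8\kappa\text{ for all left sides }B'\in(B,A)\},\\
B_A&=\{u\in B:\td(A',u)>8\kappa\text{ for all right sides }A'\in(A,B)\}.
\end{align*}
A \emph{chord} is a path in $F$ from a right side $A$ to a left side $B$. It is \emph{$\kappa$-roundable} unless it starts in $A_B$ and ends in $B_A$. By Lemma~\ref{lem:round}(b) and (c), a $\kappa$-roundable chord has a rounding that costs at most $8\eta\kappa$ more than the chord.

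The \emph{strip} $S(A,B)$ is the subgraph of $F$ induced by the vertices $x$ with
\[\td(A_B,x)+\td(x,B_A)\le2\kappa.\]
Two hopset queries compute it. Since $\lambda\le2$, it contains every chord from $A$ to $B$ that costs at most $\kappa$ and is not $\kappa$-roundable.

The \emph{halo} $S^+(A,B)$ is defined in the same way with $d$ in place of $\td$, and is used only in the analysis. It contains the strip. Each of its vertices lies on a walk from $A$ to $B$ inside the halo.

\begin{lemma}[Disjointness lemma]\label{lem:disjoint}
For a fixed scale, the halos of distinct pairs of sides are vertex-disjoint.
\end{lemma}
\begin{proof}
Suppose $x\in S^+(A,B)\cap S^+(A',B')$. Through $x$, some $a\in A_B$ reaches some $u'\in B'_{A'}$ at cost at most $4\kappa$. So $\td(a,u')\le8\kappa$, and the definitions give $B'\notin(B,A)$ and $A\notin(A',B')$. By symmetry, $B\notin(B',A')$ and $A'\notin(A,B)$.

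Thus $B'\in(A,B)\cup\{B\}$ and $A'\in(B,A)\cup\{A\}$. If $A'\neq A$, this puts $A$ in $(A',B')$, a contradiction. If $A'=A$ and $B'\neq B$, it puts $B$ in $(B',A')$, again a contradiction.
\end{proof}

Write a one-way path as $Q=Q_0g_1Q_1\cdots g_tQ_t$, where the $g_i$ are its gates. Its chords are $Q_1,\dots,Q_{t-1}$. A \emph{$\kappa$-run} is a sequence of consecutive chords of $Q$, with the gates between them, in which every chord costs at most $\kappa$ and is not $\kappa$-roundable.

Rounding all roundable chords would increase the error by a factor of $h$ at every level of the recursion, which is too much. It suffices to round a few.

\begin{lemma}\label{lem:runs}
In a one-way path $Q$, some chords can be replaced by roundings, at total extra cost at most $32\eta\,c(Q)$, so that every maximal sequence of unreplaced chords is a $\kappa$-run for some scale $\kappa$.
\end{lemma}
\begin{proof}
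We process a sequence of consecutive chords recursively, starting with all of them. Let $R$ be its most expensive chord and $\kappa$ the least scale with $\kappa\ge c(R)$. Then $\kappa\le2c(R)$.

If $R$ is $\kappa$-roundable, replace it and recurse on both sides. Otherwise, replace the nearest $\kappa$-roundable chord of the sequence on each side of $R$, where one exists, and recurse on the chords beyond these. The unreplaced chords around $R$ form a $\kappa$-run.

The step costs at most $16\eta\kappa\le32\eta\,c(R)$. We charge this to $R$, which takes no part in the recursive calls. Every sequence that we process is delimited by replaced chords or by the ends of $Q$, so no two runs are adjacent.
\end{proof}

\subsection{Shortening the walls}

\begin{lemma}[Shortening lemma]\label{lem:short}
Consider a system with $N>K$ gates and at most $2K$ walls, each with at most $\lceil N/K\rceil$ gates. For every scale $\kappa$, we can compute in $O(1)$ rounds new wall systems such that:
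\begin{itemize}
\item each has at most $K$ walls and at most $N/\rho$ gates;
\item their graphs form two families of vertex-disjoint subgraphs of $H$;
\item every $\kappa$-run is a one-way path in one of them.
\end{itemize}
\end{lemma}
\begin{proof}
\emph{The graph of strips.} Let $\Gamma$ be the multigraph with one vertex per wall and, for each nonempty strip $S(A,B)$, an edge between the walls of $A$ and $B$. Draw this edge as a path from $A$ to $B$ in the halo, extended by half-gates. By Lemma~\ref{lem:disjoint} these paths are disjoint. Contracting the arc of each wall therefore gives a plane drawing of $\Gamma$, which thus has $O(K)$ edges. Disjoint paths in a disk do not interleave, so the cyclic order of the sides determines the order of the edges at each side.

Consider a gate in a wall with right side $A$ and left side $B$. Call it \emph{retained} if its right end lies in a strip $S(A,\cdot)$ and its left end lies in a strip $S(\cdot,B)$. A $\kappa$-run uses only strips and retained gates.

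Suppose two retained gates of a wall have their right ends in different strips. Each of these ends is joined, inside its own halo, to the opposite side of its strip. The two paths are disjoint. So the gates appear along the wall in the same order as the two edges of $\Gamma$. The same holds for left ends.

Now thicken each edge of $\Gamma$ to a ribbon. As a subgraph of $F$, the strip $S(A,B)$ has a drawing in a disk with $A$ and $B$ on the boundary. Copy this drawing into its ribbon. By the previous paragraph, the retained gates can be added without crossings, so that each wall arc is crossed exactly by its retained gates, in order.

\emph{Slabs.} Treat each component of $\Gamma$ separately, and take a breadth-first search tree in it. For $i\ge0$, \emph{slab} $i$ consists of the walls with depth in $[ih,(i+2)h)$. Its graph $H'$ consists of the strips with both walls in the slab, and of the retained gates with both ends in those strips. Slabs whose indices have the same parity have vertex-disjoint graphs. The chords of a $\kappa$-run trace a walk in $\Gamma$ with at most $h$ vertices. Hence the run lies in the graph of some slab.

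\emph{New walls.} Fix a slab. Weight each dart of $\Gamma$ by the number of vertices of its strip if that strip is in $H'$, and by zero otherwise. The total is at most $4\nu$. Apply Lemma~\ref{lem:mark} to the search tree, starting the tour at its root, and let $Y$ be the marked subtree. The new gates are the gates of $H'$ that belong to walls in $Y$. All other gates become ordinary edges.

The new frame consists of the arcs of the walls in $Y$ and one border of the ribbon of each edge of $Y$. It is a tree, and it meets the drawing of $H'$ only at the new gates. We split the walls at the points where these borders attach. Then (W1) and (W3) hold.

The tree $Y$ is a union of $O(\rho)$ paths from the root, each with at most $2h$ vertices in the slab. So there are $O(h\rho)=O(\rho^3)\le K$ new walls, with $O(\rho^3N/K)\le N/\rho$ gates in total. A run in $H'$ uses at most $h$ new gates, all from left to right.

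For (W2), consider a component of $H'$ without the new gates. If it contains no old gate, it lies in a component of $F$ and is small. Otherwise, note that two old gates of $H'$ touching the same strip belong to equal or adjacent walls of $\Gamma$. So the old gates in the component belong to the walls of one component of $\Gamma-V(Y)$. Every strip that the component meets is incident to one of those walls. The darts at those walls lie in one group, so the component has at most $8\nu/\rho$ vertices.

\emph{Implementation.} One machine receives $\Gamma$, the sizes of the strips, and the first and last retained gate of each strip on each of its sides. From these it computes the slabs, the new walls and the cyclic orders of their sides, and broadcasts them.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:oneway}]
Let $N$ be the number of gates.

\emph{Base case.} If $N\le K$, apply Lemma~\ref{lem:hub} to the hopset of $F$, with all ends of gates as $Z$.

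\emph{Recursive case.} Split the walls into at most $2K$ walls of at most $\lceil N/K\rceil$ gates each. Compute the hopset of $F$ and the hubs. Apply Lemma~\ref{lem:short} at every scale, and recurse on all new systems in parallel. Let $E$ consist of the returned shortcuts, the hopset of $F$, and the shortcuts for slides. Apply Lemma~\ref{lem:hub} to $E$ and the hubs.

Modify a one-way path by Lemma~\ref{lem:runs}, and cut it at the hub of each rounding. Each piece consists of at most one run and $O(1)$ gates, slides and paths in $F$. So $E$ covers each piece, and the final set covers the path. The recursion has depth at most $\log_\rho N=O(1)$.
\end{proof}

\section{MPC algorithms for embedded planar graphs}\label{sec:alg}

\subsection{Computing hopsets}\label{sec:hopset}

In this subsection we assume that, for small instances, we can compute in $O(1)$ rounds both a hopset and the exact values $D_\ell$ with a shortest path forest. A \emph{zero forest} is a spanning forest of rooted trees in which every parent has a zero-cost arc to each of its children.

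\begin{lemma}\label{lem:few}
Given an instance $G$ with at most $\nu$ vertices and a zero forest $\cT$ with $O(\rho^2)$ trees, we can compute a hopset of $G$ in $O(1)$ rounds.
\end{lemma}
\begin{proof}
\emph{The wall system.} Extend $\cT$ to a spanning tree. Apply Lemma~\ref{lem:mark} with unit weights, so $w\le6\nu$, and let $Y$ be the marked subtree. Call a vertex of $Y$ \emph{special} if it has a marked dart, has degree at least three in $Y$, is an end of an edge of $Y\setminus\cT$, or has two children in $Y\cap\cT$. There are $O(\rho^2)$ vertices of the first three kinds. They cut $Y$ into $O(\rho^2)$ paths, each with at most one inner vertex of the fourth kind. Let $Z_0$ be the set of special vertices. Then $Y-Z_0$ consists of $h=O(\rho^2)$ disjoint zero-cost directed paths. (If there are none, put $h=1$.)

Form an expansion $\hG$ by \emph{doubling} each such path $W$. Each vertex $x\in W$ becomes two vertices $x^L,x^R$ joined by a gate, and each edge of $W$ is copied on both sides. Every other edge at $x$ attaches to the copy on its side of $Y$. Edges of $Y$ that lead to $Z_0$ attach to $x^L$. The gates of $W$ form a wall.

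Let $H=\hG-Z_0$. Then (W1) holds, and (W3) holds with $Y$ as the frame. The tour gives the cyclic order of the sides.

For (W2), consider the darts along one side of $W$, together with those of the subtrees that hang from that side. They are consecutive in the tour and unmarked, and they include a dart at every vertex of $W$. The darts of a subtree that hangs from a special vertex are also consecutive and unmarked. Every edge of $F$ lies within one such stretch of the tour or is a non-tree edge with unmarked darts. So each component of $F$ has its darts in one group, and it has at most $12\nu/\rho$ vertices.

\emph{The shortcuts.} Apply Lemma~\ref{lem:oneway} to this system and to its mirror image, in which left and right are exchanged. Add a hopset of $F$ and the shortcuts for slides. Apply Lemma~\ref{lem:hub} to $Z_0$ together with the hubs of this system. Finally, map the ends of all shortcuts back to $G$.

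\emph{Correctness.} Cut a shortest path of $G$ at its special vertices. Apart from its end arcs, each piece is a shortest path $Q$ in $G-Z_0$. Follow $Q$ until it first meets one of the paths $W$. Replace the part up to its last vertex on $W$ by the walk along $W$, and continue from there. By Observation~\ref{obs:along}, the result is a shortest path that meets each $W$ in at most one subpath. It lifts to a path of equal cost in $H$ that uses at most one gate of each wall.

Suppose two consecutive gates of this path are used in opposite directions. Then the path between them joins two distinct right sides or two distinct left sides, and we replace it by Lemma~\ref{lem:round}(a). Doing so everywhere increases the cost by a factor of at most $1+\eta$. Between these replacements, all gates are used in the same direction. So each piece between consecutive hubs or special vertices consists of one one-way path, of the system or of its mirror image, and $O(1)$ arcs, slides and paths in $F$. Lemma~\ref{lem:hub} now applies.
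\end{proof}

\begin{lemma}\label{lem:hopset}
A hopset of an instance $G$ with at most $\nu$ vertices can be computed in $O(1)$ rounds.
\end{lemma}
\begin{proof}
We recurse on the number $m$ of trees in a zero forest, starting with the forest that has no edges.

\emph{Base case.} If $m\le C\rho^2$ for a sufficiently large constant $C$, use Lemma~\ref{lem:few}.

\emph{Recursive case.} Take $X$ from Lemma~\ref{lem:trees}. The components of $G-X$ are small. Label each of their vertices by the cheapest arc into it from $X$. The exact algorithm for small instances then gives $\varphi(v)=\dist_G(X,v)$ and a shortest path forest from $X$.

Let $G'$ be the subgraph induced by the vertices with finite $\varphi$, with costs $c(u,v)+\varphi(u)-\varphi(v)\ge0$. The trees in $X$, extended by the shortest path forest, form a zero forest of $G'$ with $O(m/\rho+\rho^2)$ trees. Recurse on $G'$. Add $\varphi(v)-\varphi(u)$ to the weight of each returned shortcut $(u,v)$, which makes it a shortcut of $G$. Output these shortcuts together with a hopset of $G-X$.

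A shortest path that avoids $X$ is covered by the latter hopset. Any other shortest path consists of a path in $G-X$, one arc, and a shortest path from some $x\in X$ to some $v$. Since $\varphi(x)=0\le\varphi(v)$, the last part is matched by $O(1)$ shortcuts of weight at most
\[
(1+O(\eps))\bigl(\dist_G(x,v)-\varphi(v)\bigr)+\varphi(v)\le(1+O(\eps))\dist_G(x,v).
\]
The base case is reached after $O(\log_\rho\nu)=O(1)$ steps.
\end{proof}

\subsection{From approximate to exact distances}\label{sec:exact}

\begin{lemma}\label{lem:exact}
Suppose hopsets of instances with at most $\nu$ vertices can be computed in $O(1)$ rounds, where $\nu\ge\rho$. Then, for these instances, so can the exact values $D_\ell$ and a shortest path forest.
\end{lemma}
\begin{proof}
Let $\tau=1/\lceil\rho^{1/4}\rceil$. A hopset gives $(1+\tau^2)$-approximations of $D=D_\ell$. We use one to delete the vertices with $D=\infty$. Let $k$ be an upper bound on $D$. Fractions below have denominators $\tau^{-O(1)}$, which we clear before calling the hopset algorithm.

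\emph{Smoothing.} Call $f$ \emph{$(\theta,\zeta)$-smooth} if $f(v)\le f(u)+\theta\dist(u,v)+\zeta$ for all $u,v$. We maintain a smooth $f$ with $D\le f\le(1+\tau^2)D$. Any such approximation is $(1,\tau^2k)$-smooth.

Let $f$ be $(\theta,\zeta)$-smooth, with $\theta'=\theta+\tau\le2$. Define
\[g(v)=\min_u\bigl(f(u)+\theta'\dist(u,v)\bigr),\]
so $D\le g\le f$. If $u$ attains the minimum, then
\[
f(u)+\theta'\dist(u,v)\le f(v)\le f(u)+\theta\dist(u,v)+\zeta .
\]
Hence $\dist(u,v)\le\zeta/\tau$. By smoothness, every $x$ on a shortest $u$--$v$ path satisfies $f(v)-\Delta\le f(x)\le f(v)+\zeta$, where $\Delta=3\zeta/\tau$.

For each integer $j$, take the subgraph induced by the vertices with $f(x)\in[(j-1)\Delta,(j+2)\Delta)$. Give it costs $\theta'c$ and labels $f-(j-1)\Delta$. Each vertex is in three such subgraphs, and we run the approximation on all of them in parallel. If $f(v)\in[j\Delta,(j+1)\Delta)$, the true value at $v$ in subgraph $j$ is $g(v)-(j-1)\Delta<2\Delta$. So we learn $g(v)$ with additive error at most $2\tau^2\Delta=6\tau\zeta$.

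Taking the minimum with $f$ gives $f'$ with $g\le f'\le\min(f,\,g+6\tau\zeta)$. Since $g$ is $(\theta',0)$-smooth, $f'$ is $(\theta',6\tau\zeta)$-smooth. We repeat this at least once, and until $\zeta\le1$. This takes $O(1)$ steps and ends with $1+\tau\le\theta\le1+O(\tau)$.

\emph{Scaling.} Put $\varphi=\lfloor f/\theta\rfloor$. Then $D/\theta-1<\varphi\le D\le\ell$. On every arc, $\varphi(v)-\varphi(u)<c(u,v)+2$. So the costs $c(u,v)+1+\varphi(u)-\varphi(v)$ and the labels $\ell-\varphi$ are nonnegative integers. The new values $D'$ satisfy
\[
D-\varphi\le D'\le D-\varphi+\nu\le O(\tau k)+\nu+1 .
\]
After $O(1)$ scaling steps we have $k=O(\nu)$, and the sum of the potentials is within $O(\nu)$ of the original $D$. If we first multiply all costs and labels by $\nu^2$, rounding recovers $D$ exactly.

For the forest, run this algorithm with costs $\nu c+1$ and labels $\nu\ell$. Each vertex whose value is less than its label picks an incoming arc that attains the value. The costs are positive, so these arcs form a forest. They are also shortest path arcs for $c$.
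\end{proof}

\subsection{Single source shortest path}

\begin{proof}[Proof of Theorem~\ref{thm:sssp}]
Restrict the input to the component of the source by Theorem~\ref{thm:cz}, and reduce its degrees. We compute hopsets and exact distances by a joint recursion on the number $\nu$ of vertices.

\emph{Base case.} If $\nu\le\rho^{12}$, one machine computes all pairwise distances, and these form a hopset.

\emph{Recursive case.} Lemma~\ref{lem:hopset} computes hopsets from the two algorithms for size $12\nu/\rho$. Lemma~\ref{lem:exact} then computes exact distances.

\emph{Rounds.} The recursion has depth $O(\log n/\log(\rho/12))=O(1)$. Each call performs $O(1)$ rounds and $O(1)$ consecutive batches of parallel calls, so the total is $O(1)$ rounds. From one level to the next, bit lengths, degrees, numbers of bends, hop bounds and the constant in the error $O(\eps)$ stay bounded in terms of their previous values. So all of them obey the bounds that we assumed. There are polynomially many uses of Lemma~\ref{lem:tour}, and with high probability all succeed.

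\emph{Space.} The graphs formed in a call fall into $\OO(1)$ families, each of vertex-disjoint subgraphs of an instance handled by that call. Indeed, Lemma~\ref{lem:short} creates $O(\log n)$ families over all scales and is nested $O(1)$ times, and a smoothing step creates three. One use of Lemma~\ref{lem:tour} finds the components of a whole family. Hence all graphs in the recursion have $\OO(n)$ vertices in total.

Each nonempty graph or wall system adds $\OO(\rho^{24})$ shortcuts per vertex. A shortcut is used by $O(1)$ enclosing calls, each time in $O(\rho^{12})$ parallel Bellman--Ford computations. The total space is therefore $\OO(\rho^{36}n)\le O(n^{1+\gamma})$. Every table that we send to a single machine has $O(\rho^{24})\le O(n^\delta)$ words.
\end{proof}

\subsection{Shortest cycle, min-cut and max-flow}\label{sec:cuts}

Here all graphs are undirected. We make $\rho^{O(1)}$ parallel calls to Theorem~\ref{thm:sssp}, which we absorb by running everything with a smaller $\gamma$.

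\begin{lemma}\label{lem:pairs}
Let $a_1,\dots,a_t$ and $b_1,\dots,b_t$ be disjoint paths on one face of a drawn graph, in the cyclic order $a_1,\dots,a_t,b_t,\dots,b_1$. All values $\dist(a_i,b_i)$ can be computed within the bounds of Theorem~\ref{thm:sssp}.
\end{lemma}
\begin{proof}
We use a $\rho$-ary form of Reif's recursion~\cite{Rei83}. Scale the weights by a polynomial and perturb them randomly. With high probability all shortest paths become unique~\cite{MVV87}, so any two share at most one subpath. Let $P_i$ be the shortest $a_i$--$b_i$ path. For $i<j<i'$, the path $P_j$ lies weakly between $P_i$ and $P_{i'}$.

Compute $P_i$ for $\rho$ evenly spaced indices, including $1$ and $t$. Let $i<i'$ be consecutive among them. If $P_i$ and $P_{i'}$ share a vertex $x$, then every $P_j$ between them passes through $x$, and the distances from $x$ settle these indices. Otherwise, recurse on the subgraph between the two paths. We find it by deleting the edges that leave either path on its outer side and computing components.

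A vertex lies in at most two of these subgraphs, since it would otherwise lie on both bounding paths of the middle one. The recursion has depth $O(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cuts}]
\emph{Shortest cycle.} Reduce the degrees, which preserves the answer. If the graph fits on a machine, solve it there. Otherwise compute a shortest path tree $T$. Multiply the weights by the number of vertices plus one, and add one to each non-tree edge. Now every path of $T$ from an ancestor to a descendant is the unique shortest path between its ends.

Apply Lemma~\ref{lem:mark} with unit weights, starting at the root. Let $Z_0$ consist of the $O(\rho)$ vertices of $Y$ that have a marked dart or degree at least three. A shortest cycle $C$ meets each path $W$ of $Y-Z_0$ in at most one subpath. Otherwise a part of $W$ would replace an arc of $C$ and shorten it. There are three cases.
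\begin{itemize}
\item If $C$ meets $Z_0$, its length is the minimum of $c(e)+\dist_{G-e}(z,y)$ over the $O(\rho)$ edges $e=zy$ with $z\in Z_0$.
\item If $C$ avoids $Z_0$ and crosses some $W$, delete $Z_0$ and double $W$ without gates. Then $C$ becomes a path from $x^L$ to $x^R$ for some $x\in W$. We apply Lemma~\ref{lem:pairs} for each $W$.
\item Otherwise $C$ is a cycle of the graph $F$ obtained by deleting $Z_0$ and doubling all the paths $W$ without gates. As in Lemma~\ref{lem:few}, the components of $F$ are small, and we recurse on them.
\end{itemize}
Conversely, every candidate projects to a closed walk that uses some edge exactly once, and so contains a cycle. Hence the least candidate is the answer. The total size at most doubles at each of the $O(1)$ levels.

\emph{Cuts.} Reduce the degrees using edges whose capacity exceeds the total capacity. Trace each face by a zero-length cycle just inside its boundary. Across each edge, join the two traces by an edge whose length is the capacity. These are local changes to the drawing. Delete one edge of each trace by taking a spanning forest of the traces. The result is the dual graph with each vertex expanded into a tree. Its shortest cycle gives the global min-cut.

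The maximum $st$-flow value is the length of a shortest dual cycle that separates the faces containing $s$ and $t$. Take a shortest path $P$ from a vertex on one of these faces to a vertex on the other, and cut the plane along $P$ from one face to the other. By~\cite{IS79,Rei83}, the required length is the least distance between the two copies of a vertex of $P$. Lemma~\ref{lem:pairs} computes it.
\end{proof}

\section{Edit distance and small space}\label{sec:edit}

The weighted edit distance of two strings is the least cost of an alignment, given costs for inserting, deleting and substituting characters. It is the distance from $(0,0)$ to $(n,n)$ in the grid with arcs $(i-1,j)\to(i,j)$, $(i,j-1)\to(i,j)$ and $(i-1,j-1)\to(i,j)$. This grid is an acyclic embedded planar graph with $O(n^2)$ vertices. Longest common subsequence is the case where insertions and deletions cost $1$, matches cost $0$, and mismatches cost $2$.

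\begin{proof}[Proof of Theorem~\ref{thm:edit}]
For edit distance, apply Theorem~\ref{thm:sssp} to the grid, with parameters $\delta/2$ and $\gamma/2$.

The discrete Fr\'echet distance of $(p_i)$ and $(q_j)$ is at most $r$ if and only if a corner-to-corner path of the $n\times n$ grid visits only positions with $\|p_i-q_j\|\le r$. Theorem~\ref{thm:sssp}, with parameters $\delta/2$ and $\gamma/4$, decides this. Sort the $n^2$ candidate values of $r$ and test $n^{\gamma/2}$ of them at a time. The search ends after $O(1)$ steps.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:space}]
Undirected connectivity is in deterministic logarithmic space~\cite{Rei08}, and hence so is finding a rotation system of a planar graph~\cite{AM04}. The proof of Theorem~\ref{thm:sssp} needs coordinates and randomness only for Lemma~\ref{lem:tour} and for finding the component of the source. Given a rotation system, these tasks take logarithmic space. To build the tree, order the edges with those of $G'$ first, and keep an edge if the earlier ones do not connect its ends. To rank the tour, walk along it.

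Every other step is a local update of a list, a sort, a prefix sum, or a polynomial-time computation on $O(\rho^{24})$ words. Batching the parallel calls, the algorithm is a composition of $O(1)$ functions on polynomial-size lists. Each function is computable in polynomial time and $\OO(\rho^{C})$ space, where $C$ is an absolute constant.

Evaluate the composition by recomputing each intermediate bit when it is needed. The space bounds add and the time bounds multiply, so the time stays polynomial. Choosing $\rho$ to be a small enough power of $n$ gives space $O(n^\delta)$. The string problems follow by applying this to the grid.
\end{proof}

\section{Open questions}\label{sec:open}

\begin{description}
\item[1. Linear total space.] Can Theorem~\ref{thm:sssp} be achieved with $O(n)$ total space?
\item[2. General planar digraphs.] Cycle-symmetry is used only through Observation~\ref{obs:along}. Without it, a shortest path may return to an earlier point on the same side of a wall, and Lemma~\ref{lem:round} does not handle this. Can the assumption be removed?
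\item[3. Fewer rounds.] Can the number of rounds be made polynomial in $1/\delta$ and $1/\gamma$?
\end{description}

\end{document}
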